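\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\newcommand{\Rae}{\R_{\mathrm{an,exp}}}

\begin{document}

\title[The inner distance on singular surfaces]
{The Inner Distance on Singular Real Analytic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V\subset\R^N$ be a compact connected subanalytic set, and let $d(x,y)$
be the length of a shortest path in $V$ from $x$ to $y$. Hardt's conjecture
asserts that $d$ is subanalytic. We disprove it, already for algebraic
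surfaces with one singular point. We show:
\begin{enumerate}
\item $d$ is not subanalytic near a generic double point of a surface in
$\R^3$, nor near an ordinary cusp of a complex curve.
\item Near a rotationally symmetric singular point, $d$ is subanalytic if and
only if a sequence of residues vanishes. For an irreducible curve $y^a=x^b$
this happens exactly when the multiplicity is odd.
\item There is a compact quartic surface in $\R^3$ on which the distance from
the singular point is not even definable in $\Rae$.
\end{enumerate}
In each case the obstruction is a residue.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the regularity of the intrinsic distance function of a
singular space. Let $V\subset\R^N$ be a compact connected subanalytic set. Its
{\em inner distance} $d(x,y)$ is the infimum of the Euclidean lengths of the
paths in $V$ from $x$ to $y$. This infimum is finite and attained, and $d$ is
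continuous on $V\times V$, see \cite{KO}. We denote by $V_0$ the set of points
near which $V$ is a two-dimensional analytic submanifold, by $g$ the induced
metric on $V_0$ and by $K$ its Gauss curvature.

The following statement goes back to \cite{Ha} and is known as Hardt's
conjecture, see \cite{KO}, \cite{GG}:
\begin{center}
{\em The function $d:V\times V\to\R$ is subanalytic.}
\end{center}
It holds for curves, since arc length along a Puiseux arc is a Puiseux series.
It holds for analytic manifolds by a theorem of Tamm \cite{Ta}. For general
$V$, Kurdyka and Orro \cite{KO} showed that for each $\eps>0$ there is a
subanalytic distance which agrees with $d$ up to a factor $1+\eps$.

We show that the conjecture fails in the first remaining case, that of surfaces
with isolated singularities. By Grieser \cite{Gri}, such a surface is locally
quasi-isometric to a union of cones and horns. Our first theorem concerns the
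simplest cones. We say that $d$ has a property {\em near $p$} if its
restriction to $U\times U$ has it, where $U$ is the intersection of $V$ with
some closed ball around $p$.

\begin{theorem}\label{tcone}
In each of the following cases, $d$ is not subanalytic near $p$.
\begin{enumerate}
\item[(i)] $N=3$, $p=0$, and near $p$ the set $V$ is the zero set of an
analytic function with homogeneous expansion $F=F_2+F_3+\dots$, where the
quadratic form $F_2$ is non-degenerate and indefinite and does not divide
$F_3$.
\item[(ii)] Near $p$ the set $V$ is a complex curve with an ordinary cusp at
$p$, either in $\C^n$ or in $\C P^n$ with the Fubini-Study metric.
\end{enumerate}
\end{theorem}

In (ii) we regard $\C P^n$ as the real algebraic manifold of orthogonal
projections of rank one. Up to scale, this embedding is isometric.

\begin{example}
The surface $x^2+y^2=z^2+z^3-z^4$ is compact, has one singular point, and
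satisfies (i). Its products with spheres are counterexamples in all higher
dimensions.
\end{example}

In the presence of rotational symmetry we can say exactly when the conjecture
holds. Call $p$ a {\em point of revolution} if there is a subanalytic
diffeomorphism $\Phi$ from $(0,\eps)\times S^1$ onto a punctured neighborhood
of $p$, contained in $V_0$, such that $\Phi(f,\theta)\to p$ as $f\to0$ and
\begin{equation}\label{eqrev}
\Phi^*g=r'(f)^2\,df^2+f^2\,d\theta^2,\qquad r(f)=\sum_j a_jf^j,\quad r'>0 .
\end{equation}
Here the series converges and $j$ runs over the positive multiples of $1/m$,
for some integer $m$. Thus $r$ is the inner distance from $p$, and $2\pi f$ is
the length of the circle at that distance.

Recall that the bounded subanalytic sets are the bounded sets definable in
$\Ran$, the real field with restricted analytic functions. Adding the
exponential function gives the o-minimal structure $\Rae$, which also contains
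logarithms and irrational powers. See \cite{DM} for these notions.

\begin{theorem}\label{trev}
Near a point of revolution, $d$ is definable in $\Rae$. It is subanalytic
there if and only if $a_{2k}=0$ for all integers $k\geq1$.
\end{theorem}

Note that $2k\,a_{2k}$ is the residue of $f^{-2k}\,dr$, i.e.\ the coefficient
of $df/f$.

\begin{cor}\label{cmono}
Let $a<b$ be coprime positive integers. Let $V$ be the intersection of a closed
ball around zero with the complex curve $\{y^a=x^b\}\subset\C^2$, or with the
horn $\{(x^2+y^2)^a=z^{2b},\ z\geq0\}\subset\R^3$. Then $d$ is subanalytic near
zero if and only if $a$ is odd.
\end{cor}

\begin{example}
The body $T=\{x^2+y^2\leq z^2(1-z),\ 0\leq z\leq1\}$ is convex. Its vertex is a
point of revolution of $\partial T$ with $a_2=\sqrt2/4$. Let $X$ be a large
closed ball with the interior of $T$ removed. The nearest point projection
$X\to\partial T$ does not increase lengths, so the inner distances of $X$ and
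$\partial T$ agree on $\partial T$. Hence the conjecture also fails for convex
surfaces, and for closures of bounded semi-algebraic domains in $\R^3$.
\end{example}

In view of Theorem \ref{trev}, one might try to save the conjecture by
admitting logarithms and exponentials. Horns rule this out. Set
$P=x^2+y^2-1$ and
\begin{equation}\label{eqW}
W=\left\{(x,y,z):\ \bigl(x^2+(y+2)^2+3\bigr)z^2
   +2P\bigl(2P-(1-x)^2\bigr)=0\right\}.
\end{equation}
This is a pinched torus. It surrounds the unit circle of the plane $z=0$ from
outside, and it ends in two horns which meet at $p=(1,0,0)$.

\begin{theorem}\label{thorn}
The quartic $W$ is compact and connected, and $p$ is its only singular point.
Its inner distance has the following properties.
\begin{enumerate}
\item[(i)] Every expansion of the real field which defines $d$ defines the
exponential function. In particular, $d$ is not definable in any polynomially
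bounded structure.
\item[(ii)] The function $d(p,\cdot)$ is not definable in $\Rae$ on any
neighborhood of $p$.
\end{enumerate}
\end{theorem}

\vspace{3mm}
\noindent
{\bf Outline of the proofs:}
The starting point is an idea from Section 5 of \cite{Gri}. There a logarithm
in the leading term of a length expansion is excluded by the observation that
the derivative of a series in fractional powers has no residue. We apply this
observation in the opposite direction. We find forms with non-zero residue
whose primitives can be recovered from $d$.

The recovery is done by differentiation, which preserves definability. The
second derivatives of $d$ determine all Jacobi fields along a shortest path
(Section \ref{secjac}). If the path starts at a singular point and the
curvature along it behaves like $c/s$, with $s$ the arc length, then the second
derivative of some Jacobi field has a residue. So this field is not
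subanalytic. In Section \ref{seccone} we find such paths in the situations of
Theorem \ref{tcone}. At a point of revolution the higher derivatives of $d$
yield the primitives of all the forms $f^{-2k}dr$, and Clairaut's integral shows
that there are no other obstructions (Section \ref{secrev}).

Along the inner circle of $W$ the curvature behaves like $-c/s^4$, so the
Jacobi equation has an irregular singular point. The surface is chosen such
that one solution is an exponential. The Hessian of $d(p,\cdot)$ corresponds to
another solution, and a residue forces its asymptotic series to diverge. This
cannot happen in $\Rae$ (Section \ref{sechorn}).

\vspace{3mm}
\noindent
{\bf Further remarks and related work:}
We know of no earlier counterexample to Hardt's conjecture. Extrinsic
quantities behave much better than $d$: the length of the intersection of a
surface with a small Euclidean sphere has an expansion in rational powers and
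logarithms \cite{Gri}, and this expansion converges by Lion and Rolin
\cite{LR}. Bernig and Lytchak \cite{BL} describe the first order behavior of
the inner metric and of its geodesics. Grandjean and Grieser \cite{GG} analyze
the geodesics which leave a cuspidal singularity. In sub-Riemannian geometry,
Agrachev, Bonnard, Chyba and Kupka \cite{ABCK} found an analytic structure whose
distance is not subanalytic. There the cause is an abnormal minimizer.

The relation between Jacobi fields and derivatives of the distance is
classical. The use of divergent series to disprove definability in $\Rae$ is due
to van den Dries, Macintyre and Marker \cite{DMM}.

We leave open whether $d$ is always definable in {\em some} o-minimal
structure. The functions that we extract from $d$ are obtained by quadratures
and from Riccati equations. They belong to the Pfaffian closure of $\Ran$,
which is o-minimal \cite{Sp}, so they do not decide this question.

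\section{Jacobi fields and the distance function}\label{secjac}

Shortest paths are always parametrized by arc length, and definability is
understood with real parameters. We use two standard facts, see \cite{DM}.
First, in any expansion of the real field, limits, minima and derivatives of
definable functions are definable where they exist. The same holds for tangent
planes and gradients at points of $V_0$. Second, a function on $(0,\eps)$ which
is definable in $\Ran$ is given near zero by a convergent Puiseux series with
finitely many negative exponents.

Let $\gamma:[0,\ell]\to V$ be a shortest path with
$\gamma((0,\ell])\subset V_0$. The point $\gamma(0)$ may be singular. The
Jacobi equation along $\gamma$ is
\begin{equation}\label{eqjac}
J''(s)+K(\gamma(s))\,J(s)=0 .
\end{equation}

\begin{prop}\label{pjac}
\begin{enumerate}
\item[(a)] For $0\leq s<t<\ell$, the restriction $\gamma|_{[s,t]}$ is the only
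shortest path from $\gamma(s)$ to $\gamma(t)$. If $s>0$ then $d$ is analytic
near $(\gamma(s),\gamma(t))$, and shortest paths from $x$ to $y$ converge in
$C^1$ to $\gamma|_{[s,t]}$ as $(x,y)\to(\gamma(s),\gamma(t))$.
\item[(b)] Let $U$ be a neighborhood in $V$ of the image of $\gamma$. Suppose
that $U$ and $d|_{U\times U}$ are definable in some expansion of the real
field. Then, for every $\ell'<\ell$, the restrictions to $(0,\ell')$ of
$\gamma$ and of all solutions of \eqref{eqjac} are definable in it.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $\sigma:[s,t]\to V$ be a shortest path with the same end points. Extend
it by $\gamma|_{[t,\ell]}$. The result is again a shortest path, so it is a
geodesic wherever it lies in $V_0$. Let $\tau\leq t$ be minimal such that
$\sigma=\gamma$ on $[\tau,\ell]$. If $\tau>s$ then both curves are geodesics
near $\tau$ and agree to the right of $\tau$. Then they also agree slightly to
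the left, a contradiction. So $\sigma=\gamma$.

Now let $s>0$. By uniqueness and the Arzel\`a-Ascoli theorem, shortest paths
from $x$ to $y$ converge uniformly to $\gamma|_{[s,t]}$. So they are eventually
geodesics in a fixed compact subset of $V_0$, and the convergence is in $C^1$.
Since $\gamma$ minimizes beyond $t$, the points $\gamma(s)$ and $\gamma(t)$ are
not conjugate along $\gamma$. Hence $(y,w)\mapsto(y,\exp_yw)$ has an analytic
local inverse at $(\gamma(t),-(t-s)\gamma'(t))$, and for this branch
\begin{equation}\label{eqexp}
d(x,y)=|\exp_y^{-1}x|\qquad\text{near }(\gamma(s),\gamma(t)).
\end{equation}

(b) Fix $t\in(\ell',\ell)$ and set $q=\gamma(t)$. By (a), for $s\leq t$ the
point $\gamma(s)$ is the only $x\in U$ with $d(\gamma(0),x)=s$ and
$d(x,q)=t-s$. So $\gamma|_{[0,t]}$ is definable. The map
$$\omega(x)=-\nabla_y\,d(x,y)|_{y=q}\in T_qV_0$$
is definable as well. By \eqref{eqexp} and the first variation formula, it
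equals $\exp_q^{-1}x/|\exp_q^{-1}x|$ near each $\gamma(s)$, $0<s<t$. Thus
$\omega$ is the angular variable of geodesic polar coordinates centered at $q$.
In these coordinates $g=d\rho^2+G^2d\omega^2$, and $G(\gamma(s))=J_t(s)$, where
$J_t$ is the solution of \eqref{eqjac} with $J_t(t)=0$, $J_t'(t)=-1$. So the
norm of the differential of $\omega$ at $\gamma(s)$ is $1/J_t(s)$. This shows
that $J_t$ is definable on $(0,t)$.

If $\ell'<t_1<t_2<\ell$ then $J_{t_1}(t_1)=0\neq J_{t_2}(t_1)$. Hence $J_{t_1}$
and $J_{t_2}$ span the space of solutions.
\end{proof}

\begin{lemma}\label{lres}
If $sK(\gamma(s))$ tends to a finite limit $k\neq0$ as $s\to0$, then $d$ is not
subanalytic near $\gamma(0)$.
\end{lemma}

\begin{proof}
Suppose it is. Apply Proposition \ref{pjac} to a short initial piece of
$\gamma$. Then every non-zero solution of \eqref{eqjac} is a Puiseux series
$J=cs^\mu+\dots$ with $c\neq0$, and
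\begin{equation}\label{eqlead}
J''=-kc\,s^{\mu-1}(1+o(1)).
\end{equation}
So the coefficient $c\mu(\mu-1)$ of $s^{\mu-2}$ in $J''$ vanishes, i.e.\
$\mu\in\{0,1\}$. Two independent solutions with $\mu=1$ would have a non-zero
linear combination with $\mu>1$. Therefore some solution has $\mu=0$. For this
solution, \eqref{eqlead} says that the derivative of the Puiseux series $J'$
contains the term $-kc/s$. This is impossible.
\end{proof}

\section{Double points and cusps}\label{seccone}

We now deduce Theorem \ref{tcone} from Lemma \ref{lres}. In both cases $p$ is
an isolated singular point. So a shortest path from $p$ to a nearby point lies
in $V_0$, apart from its initial point.

\begin{proof}[Proof of Theorem \ref{tcone} (i)]
Write $F_2(x)=\frac12\langle Ax,x\rangle$, and let $H=H(x)$ be the Hessian of
$F$. It is invertible near zero, so the curvature of $\{F=0\}$ is
$$K=\det H\,\frac{\langle H^{-1}\nabla F,\nabla F\rangle}{|\nabla F|^4}.$$
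We have $\nabla F=Ax+\nabla F_3+O(|x|^3)$ and, by Euler's identity,
$Hx=Ax+2\nabla F_3+O(|x|^3)$. Therefore
$H^{-1}\nabla F=x-A^{-1}\nabla F_3+O(|x|^3)$ and
$$\langle H^{-1}\nabla F,\nabla F\rangle
 =2F_2+3F_3-\langle x,\nabla F_3\rangle+O(|x|^4)=2F_2+O(|x|^4).$$
On $V$ we have $F_2=-F_3+O(|x|^4)$. This gives
\begin{equation}\label{eqK}
K(x)=-2\det A\,\frac{F_3(x)}{|Ax|^4}+O(1).
\end{equation}
Let $\Gamma=\{F_2=0\}\cap S^2$. Since $F_2$ is irreducible, changes sign and
does not divide $F_3$, there is $\eta_0\in\Gamma$ with $F_3(\eta_0)\neq0$. It
remains to find a shortest path which leaves zero in a direction close to
$\eta_0$.

Blow up the origin, i.e.\ apply the implicit function theorem to
$\rho^{-2}F(\rho\omega)$ with $\omega\in S^2$. Near zero, $V$ is then swept out
by curves $\rho\mapsto\rho\,\omega(\rho,\eta)$, $\eta\in\Gamma$, where $\omega$
is analytic, $|\omega|=1$ and $\omega(0,\eta)=\eta$. Their speed is
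$(1+\rho^2|\omega_\rho|^2)^{1/2}$, so
\begin{equation}\label{eqd0}
|x|\leq d(0,x)\leq|x|+C|x|^3 .
\end{equation}
Let $\gamma$ be a shortest path from zero to $q=\rho\,\omega(\rho,\eta_0)$,
with $\rho$ small. For $s/2\leq s'\leq s$ let $\beta$ be the angle between
$x=\gamma(s)$ and $x'=\gamma(s')$. We have $|x'|+|x-x'|\leq s$ and
$|x-x'|\geq|x|-|x'|\cos\beta$. With \eqref{eqd0} this yields
$$|x'|(1-\cos\beta)\leq s-|x|\leq Cs^3,\qquad |x'|\geq s/4 .$$
So $\beta\leq C's$, with $C'$ independent of $q$. Summing over dyadic intervals,
we see that $\gamma(s)/|\gamma(s)|$ has a limit $\eta$ as $s\to0$, and that
$|\eta-\eta_0|=O(\rho)$. For small $\rho$ we get $F_3(\eta)\neq0$. By
\eqref{eqK} and \eqref{eqd0},
$$sK(\gamma(s))\longrightarrow-2\det A\,\frac{F_3(\eta)}{|A\eta|^4}\neq0,$$
and Lemma \ref{lres} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tcone} (ii)]
Take linear resp.\ affine coordinates centered at $p$ which are unitary at $p$.
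The curve has an injective holomorphic parametrization
$\phi(t)=t^2e_1+t^3e_2+O(t^4)$, with $e_1,e_2$ linearly independent over $\C$.
Write $\phi'=t\psi$. Then $\phi^*g=|t|^2\lambda(t)|dt|^2$, where $\lambda$ is
real analytic and $\lambda=|\psi|^2+O(|t|^4)$. Hence
$$K=-\frac{2\,\partial_t\partial_{\bar t}\log\lambda}{|t|^2\lambda},\qquad
\partial_t\partial_{\bar t}\log\lambda\,\big|_{t=0}
=\frac{|\psi|^2|\psi'|^2-|\langle\psi',\psi\rangle|^2}{|\psi|^4}\Big|_{t=0}.$$
The last number is positive, because $\psi(0)=2e_1$ and $\psi'(0)=3e_2$ are
independent. Also, $d(p,\phi(t))=(|e_1|+o(1))|t|^2$. So Lemma \ref{lres} applies
to every sufficiently short shortest path starting at $p$.
\end{proof}

\section{Points of revolution}\label{secrev}

This section contains the proofs of Theorem \ref{trev} and Corollary
\ref{cmono}. After shrinking $\eps$ we may assume that the series in
\eqref{eqrev} converges absolutely for $f\leq4\eps$. For $0<c\leq f\leq\eps$ set
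$$S(c,f)=\int_c^f\sqrt{1-c^2/u^2}\;r'(u)\,du .$$

\begin{lemma}\label{lS}
The function $S$ is definable in $\Rae$. If all $a_{2k}$ vanish then it is
definable in $\Ran$.
\end{lemma}

We postpone the proof of the lemma and first derive the theorem from it. We
write $\sqrt{1-x}=\sum_{k\geq0}b_kx^k$. All $b_k$ are non-zero, $b_1=-1/2$, and
$\sum|b_k|=2$.

\begin{proof}[Proof of Theorem \ref{trev}]
Along a unit speed geodesic, $c=f^2\dot\theta$ is constant and
$\dot r^2=1-c^2/f^2$. Suppose $c>0$. Then $\ddot r=c^2/(f^3r'(f))>0$, so $f$ has
at most one critical point, namely a minimum with value $c$. Between this
minimum and the level $f$, the geodesic sweeps out the angle $\Theta$ and has the
length $L$ given by
\begin{equation}\label{eqTL}
\Theta(c,f)=-\partial_cS,\qquad L(c,f)=S+c\,\Theta .
\end{equation}
Both are zero for $c=f$.

Consider two points close to $p$, at levels $0<f_1\leq f_2$ and with angular
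distance $\varphi\in[0,\pi]$. A shortest path between them stays in
$\{f<\eps\}\cup\{p\}$. If it avoids $p$ then it sweeps out exactly the angle
$\varphi$, since otherwise we could shorten it by rescaling its angular
coordinate. So the distance is the least of the following numbers, each of which
is the length of a path between the two points:
\begin{itemize}
\item $r(f_1)+r(f_2)$;
\item $r(f_2)-r(f_1)$, if $\varphi=0$;
\item $L(c,f_2)\pm L(c,f_1)$, for all $c\in(0,f_1]$ and both signs such that
$\Theta(c,f_2)\pm\Theta(c,f_1)=\varphi$.
\end{itemize}
The distance from $p$ itself is $r$. Together with \eqref{eqTL} and Lemma
\ref{lS}, this proves the first assertion and the sufficiency of the condition
$a_{2k}=0$.

Conversely, suppose that $d$ is subanalytic near $p$. Fix a small $f_2$. For
$0<f_1<f_2$ set $D(\varphi)=d(\Phi(f_1,0),\Phi(f_2,\varphi))$, and for
$0<c<f_1$ set
$$T(c)=S(c,f_2)-S(c,f_1)=\sum_{k\geq0}b_kI_k\,c^{2k},\qquad
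I_k=\int_{f_1}^{f_2}u^{-2k}r'(u)\,du .$$
Meridians are shortest paths. By Proposition \ref{pjac}(a), for small
$\varphi>0$ the shortest path which realizes $D(\varphi)$ has monotone $f$ and
small $c$. So \eqref{eqTL} gives
$$\varphi=-T'(c)=I_1c+O(c^3),\qquad D(\varphi)=T(c)+c\varphi .$$
Hence $D'(\varphi)=c$, and $D$ is strictly convex near zero. Moreover
$D(\varphi)>D(0)$ for $0<\varphi\leq\pi$. It follows that
$$T(c)=\min_{0\leq\varphi\leq\pi}\bigl(D(\varphi)-c\varphi\bigr)$$
for all sufficiently small $c>0$, depending on $f_1$. The right hand side is a
subanalytic function of $(c,f_1)$. Take the limit as $c\to0$ of its $2k$-th
derivative in $c$. This shows that $I_k$, as a function of $f_1$, is definable in
$\Ran$. So it is a Puiseux series, and its derivative $-f_1^{-2k}r'(f_1)$ has no
term $f_1^{-1}$. This means $a_{2k}=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lS}]
First let $c\leq f/2$. Expand both factors of the integrand and integrate term
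by term, which is allowed by absolute convergence. The terms with $j=2k$ give
logarithms, and we obtain
$$S=A(f^{1/m},c/f)-A(c^{1/m},1)+B(c)\log(f/c),$$
where
$$A(X,Y)=\sum_{j\neq2k}\frac{j\,a_jb_k}{j-2k}\,X^{mj}Y^{2k},\qquad
B(c)=\sum_{k\geq1}2k\,a_{2k}b_k\,c^{2k}.$$
Since $|j-2k|\geq1/m$ and $\sum|b_k|<\infty$, the series $A$ converges absolutely
and uniformly for $|X|^m\leq2\eps$, $|Y|\leq1$. So $A(f^{1/m},c/f)$,
$A(c^{1/m},1)$ and $B(c)$ are definable in $\Ran$ on the region in question. If
all $a_{2k}$ vanish then $B=0$.

Now let $f/2\leq c\leq f$. Write $f=c(1+\sigma^2)$ with $0\leq\sigma\leq1$, and
substitute $u=c(1+v^2)$. Then
$$S=\int_0^\sigma\frac{2v^2\sqrt{2+v^2}}{1+v^2}\,
   \sum_jj\,a_j\,c^j(1+v^2)^{j-1}\,dv .$$
This is an analytic function of $(c^{1/m},\sigma)$ on a neighborhood of
$[0,\eps^{1/m}]\times[0,1]$, so it is definable in $\Ran$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cmono}]
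Parametrize the complex curve by $(t^a,t^b)$, $t=\rho e^{i\theta}$. The metric
has the form \eqref{eqrev}, with
$$f=\rho^a\bigl(a^2+b^2\rho^{2(b-a)}\bigr)^{1/2},\qquad dr=f\,d\rho/\rho .$$
Both $\rho$ and $f^{1/a}$ are analytic coordinates at zero. Computing the residue
of $f^{-2k}dr$ in each of them, we see that $a_{2k}\neq0$ if and only if
$$f^{1-2k}=\rho^{-a(2k-1)}\bigl(a^2+b^2\rho^{2(b-a)}\bigr)^{\frac12-k}$$
has a non-zero constant term. No coefficient of the binomial series vanishes, so
this happens if and only if $2(b-a)$ divides $a(2k-1)$. For odd $a$ it never
does. For even $a$ the number $b-a$ is odd, and we can take $2k-1=b-a$.

For the horn we have $z=f^{a/b}$, so
$$r'(f)=\tfrac ab\,f^{\frac ab-1}
  \Bigl(1+\tfrac{b^2}{a^2}f^{2-\frac{2a}b}\Bigr)^{1/2}.$$
Hence $a_j\neq0$ exactly for $j=2n-(2n-1)a/b$, $n=0,1,2,\dots$. For odd $a$ none
of these is an even integer. For even $a$ the number $b$ is odd, and $2n-1=b$
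gives the even integer $b+1-a$.
\end{proof}

\section{The distance from the tip of a horn}\label{sechorn}

It remains to prove Theorem \ref{thorn}. Set
$$B=x^2+(y+2)^2+3,\qquad \Sigma=2P-(1-x)^2=(x+1)^2+2y^2-4,$$
so that $W=\{Bz^2+2P\Sigma=0\}$. Since $B>0$ and $\Sigma\leq2P$, the set $W$
consists of two graphs over the compact crescent $\{P\geq0,\ \Sigma\leq0\}$,
joined along its boundary. So it is compact and connected. At a singular point
we must have $z=0$, and $(x,y)$ must be a singular point of the curve
$P\Sigma=0$. Both conics are smooth, so $P=\Sigma=0$, and the point is $p$.

Let $\theta$ be the polar angle of $(x,y)$. The Euclidean metric is
\begin{equation}\label{eqcyl}
\bigl(d\sqrt{1+P}\,\bigr)^2+(1+P)\,d\theta^2+dz^2 .
\end{equation}
Since $P\geq0$ on $W$, no path in $W$ is shorter than the total variation of
$\theta$ along it. Hence
$$\gamma(\theta)=(\cos\theta,\sin\theta,0),\qquad0\leq\theta\leq\pi,$$
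is a shortest path in $W$ starting at $p$. Near $\gamma(\theta)$, $\theta>0$, we
use $(\theta,z)$ as coordinates on $W$, and denote the corresponding point by
$q(\theta,z)$. On the unit circle $B=8+4\sin\theta$, so the equation of $W$ gives
\begin{equation}\label{eqQ}
P=Q(\theta)z^2+O(z^4),\qquad Q(\theta)=\frac{4+2\sin\theta}{(1-\cos\theta)^2}.
\end{equation}
Thus the principal curvatures at $\gamma(\theta)$ are $1$ and $-Q(\theta)$, and
the Jacobi equation is $J''=QJ$.

Let $h=2\cot(\theta/2)$. Then $h'=-2/(1-\cos\theta)$ and $h''+(h')^2=Q$. So
$e^h$ is a Jacobi field. Further Jacobi fields are
$$J_\delta(\theta)=e^{h(\theta)}\int_\delta^\theta e^{-2h(\tau)}\,d\tau,
\qquad\delta\geq0 .$$
We set $R=J_0'/J_0$. In terms of $t=\cot(\theta/2)$ we have
\begin{equation}\label{eqR}
R=h'+\frac1{E(t)},\qquad
E(t)=2e^{4t}\int_t^\infty\frac{e^{-4u}}{1+u^2}\,du .
\end{equation}
Since $E(t)\sim1/(2t^2)$ as $t\to\infty$, it follows that
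\begin{equation}\label{eqRas}
R'=Q-R^2,\qquad\text{and}\qquad
\theta^2R\to4,\quad\theta^4Q\to16\quad\text{as }\theta\to0 .
\end{equation}

Proposition \ref{pjac} gives no information on derivatives of $d$ when one of the
two points is singular. The next lemma supplies it for $W$.

\begin{lemma}\label{lhess}
There is $\theta_0>0$ such that, for each $\theta\in(0,\theta_0)$,
$$d(p,q(\theta,z))=\theta+\tfrac12R(\theta)z^2+o(z^2)\qquad\text{as }z\to0 .$$
\end{lemma}

We also need the following theorem of van den Dries, Macintyre and Marker
\cite[Corollary 5.5]{DMM}:
\begin{quote}
{\em If a function on a half line $(t_0,\infty)$ is definable in $\Rae$ and has
an asymptotic expansion $\sum_{n\geq0}e_nt^{-n}$ as $t\to\infty$, then this
series converges for large $|t|$.}
\end{quote}
Assuming the lemma for the moment, we conclude as follows.

\begin{proof}[Proof of Theorem \ref{thorn}]
(i) If $d$ is definable then, by Proposition \ref{pjac}, so are $\gamma$ and
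$e^h$ on $(0,\pi/2)$. Since $h=2y/(1-x)$ at $\gamma(\theta)$, the exponential
function is definable on $(2,\infty)$. The functional equation then defines it on
$\R$.

(ii) Suppose $d(p,\cdot)$ is definable in $\Rae$ on a neighborhood of $p$. By
Lemma \ref{lhess}, $R(\theta)$ is the limit of
$2\bigl(d(p,q(\theta,z))-\theta\bigr)/z^2$, so it is definable for small
$\theta$. By \eqref{eqR}, $E$ is definable on a half line.

Repeated integration by parts shows that $E$ has the asymptotic expansion
$$\hat E(t)=2\sum_{k\geq0}4^{-k-1}\frac{d^k}{dt^k}\,\frac1{1+t^2},$$
where the right hand side is rearranged as a formal power series in $1/t$. It
satisfies $4\hat E-\hat E'=2/(1+t^2)$. By the theorem just quoted, $\hat E$ is
holomorphic outside a disc in $\C$, and there
$$\frac{d}{dt}\bigl(e^{-4t}\hat E(t)\bigr)=-\frac{2e^{-4t}}{1+t^2}.$$
The integral of the left hand side over a large circle is zero. The residues of
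the right hand side at $\pm i$ add up to $2\sin4\neq0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lhess}]
For the upper bound, fix $\delta\in(0,\theta)$. Follow $\gamma$ from $p$ to
$\gamma(\delta)$, and then follow the curve $\tau\mapsto q(\tau,v(\tau))$,
$\delta\leq\tau\leq\theta$, where $v=zJ_\delta/J_\delta(\theta)$. By
\eqref{eqcyl} and \eqref{eqQ}, the length of this path is
$$\theta+\frac12\int_\delta^\theta\bigl((v')^2+Qv^2\bigr)\,d\tau+O(z^4)
=\theta+\frac12\,\frac{J_\delta'(\theta)}{J_\delta(\theta)}\,z^2+O(z^4).$$
The error term depends on $\delta$. We first let $z\to0$ and then $\delta\to0$.
Since $J_\delta'(\theta)/J_\delta(\theta)\to R(\theta)$, the upper bound follows.

For the lower bound we construct a function with gradient of norm at most one on
all of $W'=W\cap\{0<\theta<\theta_0\}$, where $\theta_0\leq\pi/2$ will be chosen
small. On $W'$ we have
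$$0\leq1-x\leq1-\cos\theta,\qquad B=P+4y+8\geq8+4\sin\theta .$$
The equation of $W$ reads $Bz^2=2P\bigl((1-x)^2-2P\bigr)$. It implies
$Bz^2\leq2P(1-x)^2$ and $2P\leq(1-x)^2$. Therefore
\begin{equation}\label{eqbounds}
Q(\theta)z^2\leq P\leq\theta^4/8\qquad\text{on }W' .
\end{equation}
By \eqref{eqcyl}, the metric of $W'$ is thus at least
$(1+Qz^2)\,d\theta^2+dz^2$. With a constant $M\geq1$ to be chosen, set
$$w(\theta,z)=\theta+\tfrac12R(\theta)z^2-M\theta^{-6}z^4,\qquad
\zeta=z^2/\theta^4 .$$
We require $M\theta_0\leq1$, and $\theta^2R\geq3$ on $(0,\theta_0)$. In the
following estimates the implied constants do not depend on $M$. By
\eqref{eqRas} and \eqref{eqbounds} we have $\zeta=O(\theta^4)$, and both $Qz^2$
and $R^2z^2$ are $O(\zeta)$. Now
$$w_\theta=1+\tfrac12(Q-R^2)z^2+6M\theta\zeta^2,\qquad\text{so}\qquad
\frac{w_\theta^2}{1+Qz^2}=1-R^2z^2+O(\zeta^2).$$
Since $M^2\zeta=O(1)$, we also have
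$$w_z^2=R^2z^2-8M\theta^2R\,\zeta^2+16M^2\zeta^3
\leq R^2z^2-24M\zeta^2+O(\zeta^2).$$
Adding, we find a constant $C$, independent of $M$, such that
$$|\nabla w|_g^2\leq\frac{w_\theta^2}{1+Qz^2}+w_z^2\leq1+(C-24M)\zeta^2
\qquad\text{on }W'.$$
Choose $M\geq C/24$, and then $\theta_0$. Then $|\nabla w|_g\leq1$ on $W'$. Also,
$w\to0$ at $p$, because $z^2=O(\theta^8)$.

Finally, let $0<\theta<\theta_0$ and let $z$ be small. By the upper bound, a
shortest path from $p$ to $q(\theta,z)$ has length less than $\theta_0$. So the
polar angle stays in $(-\theta_0,\theta_0)$ along it. The only point of $W$ with
polar angle zero is $p$, and the path does not return to $p$. Hence it lies in
$W'$, apart from its initial point, and
$$d(p,q(\theta,z))\geq w(\theta,z)=\theta+\tfrac12R(\theta)z^2+O(z^4).
\qedhere$$
\end{proof}

\begin{remark}
Many other equations occur in the same way. Let $Q$ be any positive analytic
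function on $(0,1]$ which is definable in $\Ran$. Let $V$ be the closure of the
surface
$$P=Q(\theta)z^2,\qquad 0<\theta\leq1,\qquad z^2\leq\theta/(1+Q(\theta)).$$
It is compact and subanalytic. As above, the arc of the unit circle in $V$ is a
shortest path with Jacobi equation $J''=QJ$. By Proposition \ref{pjac}, a
structure which defines the inner distances of all compact subanalytic surfaces
must therefore define, near zero, all solutions of all these equations.
\end{remark}

\begin{thebibliography}{ABCK}

\bibitem[ABCK]{ABCK} A.~Agrachev, B.~Bonnard, M.~Chyba and I.~Kupka,
{\em Sub-Riemannian sphere in Martinet flat case},
ESAIM Control Optim. Calc. Var. {\bf 2} (1997), 377--448.

\bibitem[BL]{BL} A.~Bernig and A.~Lytchak,
{\em Tangent spaces and Gromov-Hausdorff limits of subanalytic spaces},
J. Reine Angew. Math. {\bf 608} (2007), 1--15.

\bibitem[DMM]{DMM} L.~van den Dries, A.~Macintyre and D.~Marker,
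{\em Logarithmic-exponential power series},
J. London Math. Soc. (2) {\bf 56} (1997), 417--434.

\bibitem[DM]{DM} L.~van den Dries and C.~Miller,
{\em Geometric categories and o-minimal structures},
Duke Math. J. {\bf 84} (1996), 497--540.

\bibitem[GG]{GG} V.~Grandjean and D.~Grieser,
{\em The exponential map at a cuspidal singularity},
J. Reine Angew. Math. {\bf 736} (2018), 33--67.

\bibitem[Gri]{Gri} D.~Grieser,
{\em Local geometry of singular real analytic surfaces},
Trans. Amer. Math. Soc. {\bf 355} (2003), 1559--1577.
Section numbers refer to the preprint of January 1999.

\bibitem[Ha]{Ha} R.~Hardt,
{\em Some analytic bounds for subanalytic sets},
in: Differential Geometric Control Theory, Progr. Math. {\bf 27},
Birkh\"auser, 1983, 259--267.

\bibitem[KO]{KO} K.~Kurdyka and P.~Orro,
{\em Distance g\'eod\'esique sur un sous-analytique},
Rev. Mat. Univ. Complut. Madrid {\bf 10} (1997), 173--182.

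\bibitem[LR]{LR} J.-M.~Lion and J.-P.~Rolin,
{\em Int\'egration des fonctions sous-analytiques et volumes des sous-ensembles
sous-analytiques},
Ann. Inst. Fourier {\bf 48} (1998), 755--767.

\bibitem[Sp]{Sp} P.~Speissegger,
{\em The Pfaffian closure of an o-minimal structure},
J. Reine Angew. Math. {\bf 508} (1999), 189--211.

\bibitem[Ta]{Ta} M.~Tamm,
{\em Subanalytic sets in the calculus of variation},
Acta Math. {\bf 146} (1981), 167--199.

\end{thebibliography}

\end{document}
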